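\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{keylemma}[theorem]{Key Lemma}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\mm}{\mathfrak m}
\newcommand{\DD}{\mathfrak D}
\newcommand{\LL}{\mathcal L}
\newcommand{\lps}[1]{(\!(#1)\!)}
\newcommand{\partt}[2]{\medskip\noindent #1) \textit{#2}\par\nopagebreak\smallskip}

\title{Lifting cyclic covers over optimal rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

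\begin{document}

\begin{abstract}
We sharpen the boundedness part of Pop's theorem on the Oort Conjecture.
Given a lifting over $R$ of a quotient of a cyclic $p$-power cover, with a
branch point of degree prime to $p$, we prolong it by one step over any
extension that contains the relevant roots of unity and a $p$-th root modulo
$\zeta_p-1$ of a uniformizer of $R$. The condition on the uniformizer is
necessary, the resulting degree bound $p^r$ for $r$ steps is optimal, and
without the branch point there is no bound. In particular, the minimal ring
clause of Sa\"\i di's refined Oort Conjecture is false for every $p$. We also
show that over an arbitrary field $k$, perfect or not, every automorphism of
$k[[z]]$ of order $p^n$ lifts over the Cohen ring of $k$ with $\zeta_{p^n}$
adjoined.
\end{abstract}

\maketitle

\section{Introduction}

This note is about the rings over which cyclic covers of curves can be lifted
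to characteristic zero. Let $k$ be algebraically closed of characteristic
$p>0$. By \textsc{Obus--Wewers} \cite{OW} and \textsc{Pop} \cite{Po}, every
Galois cover of smooth projective $k$-curves with cyclic inertia groups lifts,
as Oort had conjectured. Pop's main theorem also bounds the ring: one can use
$W(k)[\pi_\delta]$, for an unspecified algebraic integer $\pi_\delta$ that
depends on a bound $\delta$ for the local differents. A much more precise
prediction, in which a lifting of a quotient is prescribed, was made by
\textsc{Sa\"\i di} \cite[Conj-O-Rev]{Sa}.

\medskip
\textbf{Refined Oort Conjecture.} \textit{Let $Y\to X$ be a cyclic cover of
degree $e$ of smooth projective $k$-curves. Every smooth lifting over $R$ of a
quotient cover is dominated by a smooth lifting of $Y\to X$ over a finite
extension $R'$ of $R$, and one can take for $R'$ the smallest extension
containing the $e$-th roots of unity.}
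\medskip

We show that the last clause is false, and we find what has to replace it. The
same construction proves the local Oort Conjecture over arbitrary fields, with
no extension of the residue field.

\medskip
\textbf{Notation:} Throughout, $R\subset R'$ are complete discrete valuation
rings of characteristic zero, with maximal ideals $\mm\subset\mm'$ and residue
fields $k\subset k'$ of characteristic $p$. We write $\varpi$ for a uniformizer
of $R$, $v$ for the valuation with $v(p)=1$, $\zeta_j$ for a primitive $j$-th
root of unity, and $\lambda=\zeta_p-1$. A \textsf{smooth lifting} of a cyclic
extension $k[[t]]\subset k[[z]]$ is a cyclic extension $R[[T]]\subset R[[Z]]$
that reduces to it, together with its group. Its \textsf{branch points} are
closed points of the generic fiber, and their degrees are taken over $\Frac R$.
If $k[[t]]\subset k[[z]]\subset k[[x]]$ is a larger cyclic extension, the
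lifting \textsf{prolongs over} $R'$ if there is a smooth lifting
$R'[[T]]\subset R'[[Z]]\subset R'[[X]]$ of the whole tower, cyclic over
$R'[[T]]$, whose lower step is the given one.

\begin{theorem}\label{tower}
Let $k$ be perfect and $n,r\ge1$. Let $k[[t]]\subset k[[x]]$ be cyclic of
degree $p^{n+r}$. Consider a smooth lifting over $R\ni\zeta_{p^n}$ of its
subextension of degree $p^n$, having a branch point of degree prime to $p$.
\begin{itemize}
\item[1)] If $r=1$, it prolongs over every finite extension
$R'\ni\zeta_{p^{n+1}}$ in which $\varpi$ is a $p$-th power modulo $\lambda$.
\item[2)] If $\zeta_{p^{n+r}}\in R$, it prolongs over $R[\varpi^{1/p^r}]$.
\item[3)] If $R=W(k)[\zeta_{p^n}]$, it prolongs over $W(k)[\zeta_{p^{n+r}}]$.
\end{itemize}
\end{theorem}

These rings depend neither on the different nor on the prescribed lifting. The
hypothesis on branch points can always be achieved by adjoining one of them to
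$R$. It is automatic unless the last upper jump of the subextension is $-1$
modulo $p$.

\begin{theorem}\label{absolute}
Let $k$ be any field of characteristic $p$, and let $R\ni\zeta_{p^n}$ have
residue field $k$; for instance $R=\mathcal C[\zeta_{p^n}]$, with $\mathcal C$
a Cohen ring of $k$.
\begin{itemize}
\item[1)] Every cyclic extension $k[[t]]\subset k[[z]]$ of degree not divisible
by $p^{n+1}$ has a smooth lifting over $R$ whose group fixes the point $Z=0$.
\item[2)] Let $Y\to X$ be a $G$-cover of smooth projective $k$-curves. Suppose
that at each ramification point the residue field is separable over $k$, and
the inertia group is cyclic, of order not divisible by $p^{n+1}$, and central
in the decomposition group. Then $Y\to X$ lifts to a $G$-cover of smooth
projective $R$-curves.
\end{itemize}
\end{theorem}

Separability and centrality in 2) hold if the ramification points are
$k$-rational, or if $k$ is perfect and $G$ is abelian. The root of unity in 1)
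is needed, because an automorphism of order $p^n$ fixing $Z=0$ has a primitive
$p^n$-th root of unity as its derivative there. The next result says that
Theorem~\ref{tower} is sharp as well.

\begin{theorem}\label{sharp}
Let $k$ be perfect, and let $R'$ denote finite extensions of $R\ni\zeta_p$.
\begin{itemize}
\item[1)] Let $\zeta_{p^2}\in R'$. All the liftings in Theorem~\ref{tower} with
$n=r=1$ prolong over $R'$ if and only if $\varpi$ is a $p$-th power in
$R'/\lambda$.
\item[2)] For all $n,r\ge1$ there are $R\ni\zeta_{p^{n+r}}$ and a lifting as in
Theorem~\ref{tower} which prolongs over $R'$ only if $p^r$ divides the
ramification index $e(R'/R)$.
\item[3)] Let $v(\varpi)<v(\lambda)/(4p)$, and drop the hypothesis on branch
points. For every $a\ge1$ there is a lifting, with $n=r=1$, which prolongs over
$R'$ only if $p^a$ divides $e(R'/R)$.
\end{itemize}
\end{theorem}

By 1), the last clause of the Refined Oort Conjecture fails for every $p$,
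already for $\ZZ/p^2$ and $R=W(k)[\zeta_{p^2}]$; see Remark~\ref{globalex}. For
$r>1$ we obtain the optimal degree, but we do not characterize all the
extensions $R'$ that work.

\medskip
\textbf{Historical Note:} For algebraically closed $k$, liftings over
cyclotomic rings were constructed by \textsc{Sekiguchi--Oort--Suwa} \cite{SOS}
for $\ZZ/p$ and by \textsc{Green--Matignon} \cite{GM} for $\ZZ/p^2$. That such
rings always suffice is the ring-specific form of the Oort Conjecture, see
\cite[Conjecture~5.5]{Ob}; it is the case $k=\bar k$ of
Theorem~\ref{absolute}. On lifting in towers, \textsc{Dang} proved the equal
characteristic analogue \cite{Da1} and studied the group $\ZZ/4$ in \cite{Da2}.
Recently \textsc{Kalita--Ray} \cite{KR} proved that prescribed liftings prolong
over some finite extension, also for metacyclic groups. They explicitly leave
aside Sa\"\i di's requirement on the ring. For dihedral groups see also
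\textsc{Hayashi} \cite{Ha}. We use none of these lifting theorems, nor
\cite{OW} or \cite{Po}; from \cite{SOS} we take the equation in degree $p$.

\medskip
\textbf{About the proof:} The main tool is Key Lemma~\ref{key}. To add a Kummer
step to a lifting, one needs an eigenvector of the group that is a $p$-th power
modulo $\lambda^p$ and has few zeros. This point of view goes back to
\textsc{Sekiguchi--Suwa} \cite{SS}, and $p$-th roots of coefficients already
occur in \cite{GM} and \cite{OW}. We get the eigenvector from the $p$-th power
of a Lagrange resolvent. The only term in the way is a norm, and it can be
controlled once certain coefficients are $p$-th powers modulo $\lambda$.
Theorem~\ref{absolute} needs in addition that the quotient of a cyclic
extension by its subgroup of order $p$ descends from $k$ to $k^p$. We deduce
this from an estimate for the differential form that underlies
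\textsc{Kato}'s refined Swan conductor \cite{Ka2}. The congruences for norms in
sections 3 and 5 are of the kind used in the theory of the field of norms
\cite{Wi}.

\section{Recalling standard facts}

In this section $k$ is any field of characteristic $p$, and $\wp(y)=y^p-y$.

\partt{A}{Jumps, differents and traces}

Let $K=k\lps t\subset L=k\lps z$ be cyclic of degree $q=p^n$, $n\ge 1$, with
generator $\sigma$. For $k\subset k'$ write $K_{k'}=k'\lps t$ and
$L_{k'}=k'\lps z$. Ramification jumps do not change under this operation, so
the formulas of \cite[III, IV]{Se1} apply. The upper jumps $m_1<\dots<m_n$
satisfy $m_{i+1}\ge pm_i$. Let $m=m_n$, let $l$ be the last lower jump, and put
\[
q_0=q/p,\qquad \tau=\sigma^{q_0},\qquad F=L^\tau .
\]
Then $v_L(\tau z/z-1)=l$, the integer $l$ is prime to $p$, and $l\ge q_0$. The
exponents of the differents of $L|K$ and $F|K$ are $d=q(m+1)-l-1$ and
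$d_0=q_0(m+1)-l-1$. Hence
\begin{equation}\label{diff}
d=d_0+(p-1)q_0(m+1)=pd_0+(p-1)(l+1),\qquad d_0\le q_0m .
\end{equation}
On any ring with an action of $\sigma$ we use the operators
\[
\Tr=\sum_{j=0}^{q-1}\sigma^j,\qquad S=\sum_{j=0}^{q_0-1}\sigma^j,\qquad
\tr=\sum_{j=0}^{p-1}\tau^j,\qquad \Nm(h)=\prod_{j=0}^{p-1}\tau^jh .
\]
Thus $\Tr=S\circ\tr$ and $(\sigma-1)S=\tau-1$. In $L$ one has
\begin{equation}\label{trace}
\Tr\big(z^jk[[z]]\big)=t^{\lfloor (j+d)/q\rfloor}k[[t]] .
\end{equation}

The \textsf{geometric jump} of $a\in L$ is the jump of $\wp(y)=a$ over
$L_{\bar k}$, or $0$ if this equation splits. The geometric jump of a sum is at
most the larger of the two geometric jumps. If $f\in K$ has geometric jump
$\mu\ge m$ over $K$, then it has geometric jump at most $l+q(\mu-m)$ over $L$,
with equality for $\mu>m$; if $\mu<m$, its jump over $L$ is less than $l$. If
$M\supset L$ is totally ramified and cyclic of degree $pq$ over $K$, with last
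upper jump $m+N$, then $N\ge(p-1)m$ and $M|L$ has jump $l+qN$.

\partt{B}{Artin--Schreier--Witt equations}

For $a$ algebraic over $K$ let $\|a\|=\max(0,-v_K(a))$, where $v_K(t)=1$. Put
$m_0=0$. Call a Witt vector $(f_1,\dots,f_n)$ defining $L|K$ \textsf{reduced}
if for each $i$ either $\|f_i\|\le pm_{i-1}=m_i$, or $\|f_i\|=m_i>pm_{i-1}$ is
prime to $p$. Reduced vectors exist by the following fact, in which $n=0$ is
allowed.

\begin{fact}\label{asw}
Let $M\supset L$ be totally ramified and cyclic of degree $pq$ over $K$. Every
reduced vector for $L|K$, with solution $(y_1,\dots,y_n)$, extends to a reduced
vector $(f_1,\dots,f_{n+1})$ for $M|K$. The extension $M|L$ is given by
$\wp(y)=f_{n+1}+c$, where $c$ is a polynomial over $\FF_p$ in the $f_i,y_i$
with $i\le n$, and $\|c\|\le pm_n$.
\end{fact}

\begin{proof}
Extend the vector to one that defines $M$, and make $\|f_{n+1}\|$ minimal
modulo $\wp(K)$. The bound on $c$ holds because Witt addition is isobaric and
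$\|f_i\|,\|y_i\|\le m_n/p^{n-i}$. By \cite{Br}, a vector with
$p^{n+1-i}\|f_i\|\le pm_n$ for all $i$ has last upper jump at most $pm_n$. This
settles the case $\|f_{n+1}\|\le pm_n$. Suppose $\|f_{n+1}\|>pm_n$. If this
number were divisible by $p$, the leading coefficient of $f_{n+1}$ would not be
a $p$-th power, and $M|L$ would have a residue extension. So it is prime to
$p$. Comparing with $(f_1,\dots,f_n,0)$ gives $m_{n+1}=\|f_{n+1}\|$.
\end{proof}

\begin{fact}[\cite{Se2}]\label{serre}
For a derivation $\delta$ of a field of characteristic $p$, the map
$(a_1,\dots,a_{n+1})\mapsto\sum_i a_i^{p^{n+1-i}-1}\delta a_i$ is additive on
Witt vectors.
\end{fact}

\partt{C}{The different criterion}

The following is a case of the criterion of \textsc{Kato} \cite{Ka1} and
\cite{GM}. We include the proof, since $k$ may be imperfect. A bar denotes
reduction modulo the uniformizer of the base ring.

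\begin{fact}\label{smooth}
Let $\zeta_p\in R$ and $B=R[[Z]]$. Let $w=\gamma^p(1+\lambda^pc)$, where
$\gamma\in B_{(\varpi)}^\times$, $c\in B_{(\varpi)}$, and $\bar c$ has
geometric jump $j>0$. Let $\nu$ be the number of geometric points of the
generic fiber at which the order of $w$ is prime to $p$. Then $j\le\nu-1$. If
$j=\nu-1$ and $\wp(y)=\bar c$ defines a totally ramified extension $k\lps x$ of
$k\lps z$, then the normalization of $B$ in $\Frac(B)(w^{1/p})$ is $R[[X]]$,
with reduction $k[[x]]$.
\end{fact}

\begin{proof}
The normalization $B_1$ is normal of dimension two, hence free over $B$. Put
$w^{1/p}=\gamma(1+\lambda y)$. Since $\lambda^{p-1}/p\equiv-1$ modulo $\mm$,
the equation for $y$ reduces to $\wp(y)=\bar c$. So $\varpi$ is unramified, and
$B_1/\varpi$ is an order in the corresponding field. All other ramification is
tame, so the discriminant of this order has valuation $(p-1)\nu$. Over $\bar k$
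the discriminant of the maximal order has valuation $(p-1)(j+1)$. This gives
the inequality. Under the further hypotheses it gives $B_1/\varpi=k[[x]]$,
whence $B_1=R[[X]]$.
\end{proof}

\section{Prolonging a lifting by one step}

We consider the following condition on $R\subset R'$, where $\zeta_p\in R$:
\begin{equation}\tag{F}\label{F}
k\subset k'^{\,p},\quad\text{and every element of $\mm$ has the form
$a^p+\lambda e$ with $a,e\in\mm'$.}
\end{equation}

\begin{keylemma}\label{key}
In the notation of section 2, A), let $\zeta_q\in R$ and $\zeta_{pq}\in R'$,
and assume \eqref{F}. Let $R[[T]]\subset R[[Z]]$ be a smooth lifting of
$k[[t]]\subset k[[z]]$ with a branch point of degree prime to $p$. Let
$M\supset L_{k'}$ be a totally ramified cyclic extension of $K_{k'}$ of degree
$pq$, with last upper jump $m+N$. Suppose that $M|L_{k'}$ is given by
\[
\wp(y)=a+f_0,\qquad a\in L,\quad\|a\|\le m+N,\quad f_0\in t^{-N}k'[[t]],
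\]
where $\wp(y)=a$ defines a cyclic extension of $K$ of degree $pq$. Then the
lifting prolongs over $R'$ to a smooth lifting of the ring of integers of $M$.
\end{keylemma}

The proof occupies this section. Put $A=R[[T]]$, $B=R[[Z]]$ and
$C=B^\tau=R[[Z_0]]$, where $Z_0=\Nm(Z)$. Let $A',B',C'$ be the corresponding
rings over $R'$. All six are factorial. Put $\xi=\zeta_{pq}$, $\zeta=\xi^p$,
$\eta=\xi^q$, take $\lambda=\eta-1$, and set
\[
\Pi=\sum_{j=0}^{q-1}\zeta^{-j}\sigma^j,\qquad
\Pi_0=\sum_{j=0}^{q_0-1}\zeta^{-j}\sigma^j .
\]
An \textsf{eigenvector} is an element $w$ with $\sigma w=\zeta w$. The image of
$\Pi$ consists of eigenvectors.

\partt{A}{The $p$-th power of a resolvent}

Let $H_i=\sigma^iH$, $i\in\ZZ/q$, be indeterminates, and put
$\gamma(H)=\sum_{i=0}^{q-1}\xi^{-i}H_i$. For a polynomial $\Phi$ in the $H_i$
we write $\Phi(h)$ for its value at $H_i=\sigma^ih$.

\begin{lemma}\label{resolvent}
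There are forms $\Psi,\Phi$ of degree $p$ over $\ZZ[\xi]$, and
$\epsilon\in\ZZ[\xi]$ congruent to $-1$ modulo $\xi-1$, such that
\begin{equation}\label{res}
\gamma(H)^p=\Pi(\Psi)+p\lambda\,\Phi+p\epsilon\,\Pi_0(\Nm H).
\end{equation}
The reduction $\bar\Phi$ of $\Phi$ modulo $\xi-1$ satisfies
\begin{equation}\label{cocycle}
(\sigma-1)\bar\Phi=H^p-\Tr(H)^{p-1}H-\Nm(H).
\end{equation}
\end{lemma}

\begin{proof}
For a monomial $\mu$ of degree $p$, let $c_\mu$ be its multinomial coefficient
and $|\mu|$ the sum of its indices, taken in $[0,q-1]$. Then
$\gamma^p=\sum c_\mu\xi^{-|\mu|}\mu$. For $0\le j<q$ one has
$|\sigma^j\mu|=|\mu|+pj-q\kappa_j$ with integers $\kappa_j$. Thus a free orbit
contributes
\[
c_\mu\xi^{-|\mu|}\sum_{j=0}^{q-1}\zeta^{-j}\eta^{\kappa_j}\sigma^j\mu .
\]
For $\mu=H^p$ all $\kappa_j$ vanish. For the other orbits $p$ divides $c_\mu$,
so the contribution is $\Pi(c_\mu\xi^{-|\mu|}\mu)$ modulo $p\lambda$. A
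monomial with nontrivial stabilizer is fixed by $\tau$, so the only orbit that
is not free is that of $\Nm H$. It contributes
$p!\,\xi^{-|\Nm H|}\,\Pi_0(\Nm H)$. With Wilson's theorem this proves
\eqref{res}.

Next, $\sigma\gamma=\xi(\gamma-\lambda\eta^{-1}H)$ and
$(\sigma-\zeta)\Pi_0(\Nm H)=-\zeta\eta^{-1}\lambda\Nm H$. Apply $\sigma-\zeta$
to \eqref{res}, divide by $p\lambda$, and reduce. The left side becomes
$H^p-\Tr(H)^{p-1}H$, and the right side becomes $(\sigma-1)\bar\Phi+\Nm H$.
\end{proof}

\partt{B}{A family of Kummer extensions}

The primes of $B$ of height one that ramify over $A$ are the prime factors $P$
of $\tau Z-Z$. They account for $l+1$ geometric points of the generic fiber.
Let $e_P$ be the ramification index of $P$; it is divisible by $p$.

Take a nonzero eigenvector $E\in\Frac B$. Dividing by an element of $\Frac A$,
we may assume that its divisor is supported on the $P$. Then
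$\bar E\in K^\times$. Multiply $E$ by a power of the distinguished polynomial
of a branch point of degree prime to $p$, by a power of $T^p$, and by a unit of
$A$, so as to get
\[
\bar E=t^{-N}.
\]
This is the only use of the hypothesis on branch points. Away from the $P$, all
multiplicities of $E$ are divisible by $p$. So $E=\Lambda^pE_0$, where $E_0$ is
a unit times a product of the $P$ with exponents in $[0,p-1]$. Define the
$\sigma$-stable fractional ideal
\[
\LL=\ell B',\qquad \ell=\Lambda\prod_PP^{1-e_P/p}.
\]
We have $E\in\LL^p$. If $w\in\LL^p$ is an eigenvector, then $w/E\in\Frac A'$
has order greater than $-e_P$ at the primes of $B'$ above $P$, and no other
poles. Hence
\begin{equation}\label{eigen}
\text{the eigenvectors in $\LL^p$ form the module $EA'$.}
\end{equation}
The different $\DD$ of $C|A$ has exponent $e_P/p-1$ at the prime $\Nm(P)$.
Therefore $\Nm(\ell)C=\Nm(\Lambda)\DD^{-1}$.

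The element $E/\Nm(\Lambda)\in B$ is $\tau$-invariant modulo $\lambda$. Now
$(B/\lambda)^\tau=C/\lambda$. Indeed, this holds after localizing at $\varpi$,
where $B|C$ is \'etale; moreover $B=\bigoplus_{i<p}CZ^i$, and $C/\lambda$
embeds in its localization. So
\[
E=\Gamma+\lambda E_1,\qquad \Gamma\in\Nm(\Lambda)C,\quad E_1\in\Lambda^pB .
\]
From $\tau E=\eta E$ we get $\tau y_0=y_0+1$ for $y_0=t^N\bar E_1\in L$. We may
and do assume
\[
v_L(y_0)=-l .
\]
To see this, choose $y_*\in L$ of valuation $-l$ with $\tau y_*=y_*+1$. The
difference $\bar E_1-t^{-N}y_*$ lies in $F$. As $p\nmid l$, its valuation is at
least that of $\bar E_1$. So it lifts to some $g\in\Nm(\Lambda)C$, and we
replace $(\Gamma,E_1)$ by $(\Gamma+\lambda g,E_1-g)$.

For $h\in L_{k'}$ define
\[
\Theta(h)=\bar\Phi(h)+S\big(y_0\Nm(h)\big).
\]
This map is homogeneous of degree $p$ over $k'$ and takes $L$ into $L$. By
\eqref{cocycle},
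\begin{equation}\label{theta}
(\sigma-1)\Theta(h)=h^p-\Tr(h)^{p-1}h,\qquad v_L(\Theta(h))\ge p\,v_L(h)-l .
\end{equation}
Finally put $J=z^{-q_0N-d_0}k'[[z]]$.

\begin{lemma}\label{family}
Let $h\in J$ with $\Tr h=1$, and let $f\in t^{-N}k'[[t]]$. Then $\Theta(h)+f$
has geometric jump at most $l+qN$. If $\wp(y)=\Theta(h)+f$ defines $M$, then
the conclusion of Key Lemma~\ref{key} holds.
\end{lemma}

\begin{proof}
We first lift $h$. Since $\Gamma\DD^{-1}\subset\Nm(\ell)C$, Weierstrass
preparation gives $\Gamma\DD^{-1}=\Nm(\ell)Q(Z_0)C$ for a distinguished
polynomial $Q$ over $R$, say of degree $s$. By \eqref{F} its lower coefficients
are $a_i^p+\lambda e_i$, with $a_i,e_i\in\mm'$. Put
\[
h_0=\ell\cdot\Big(Z^s+\sum_{i<s}a_iZ^i\Big).
\]
The norm of a sum is the sum of the norms plus the $\tr$ of a sum of mixed
products. Here every mixed product contains some $a_i$. Hence
\[
\Nm(h_0)\in\Nm(\ell)Q(Z_0)+\lambda\mm'\LL^p+\tr(\mm'\LL^p).
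\]
In particular $v_L(\bar h_0)=v_F(\bar\Gamma)-d_0=-q_0N-d_0$, so $\bar h_0$
generates $J$. Lift $h$ to a multiple $\tilde h\in h_0B'\subset\LL$. As the
norm is multiplicative,
\[
\Nm(\tilde h)\equiv\Gamma x+\tr(u)\pmod{\lambda\mm'\LL^p},\qquad
x\in\DD^{-1}C',\quad u\in\mm'\LL^p .
\]
Here $\bar x=t^N\Nm(h)$, $S(x)\in A'$ and $E_1x\in\LL^p$. We have
$\Pi_0(Ex)=E\,S(x)$, and $\Pi_0(\tr u)\equiv\Pi(u)$ modulo $\lambda\mm'\LL^p$.
Consequently
\[
\Pi_0(\Nm\tilde h)\equiv E\,S(x)+\Pi(u)-\lambda\,\Pi_0(E_1x)
\pmod{\lambda\mm'\LL^p}.
\]
Put $\gamma=\gamma(\tilde h)$, so that $\bar\gamma=\Tr h=1$. By \eqref{res} and
\eqref{eigen},
\[
\gamma^p=w_0+p\lambda c,\qquad w_0\in EA',\quad c\in\LL^p,\quad
\bar c=\bar\Phi(h)+S(\bar E_1\bar x)=\Theta(h).
\]

Lift $t^Nf$ to $g\in A'$ and put $w=w_0+\lambda^pEg$. Then
$w=\gamma^p(1+\lambda^pc_1)$ with $\bar c_1=\Theta(h)+f$. This element has
positive geometric jump. Indeed, if it were $\wp(b)$ over the algebraic closure
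of $k'$, then \eqref{theta} would give $(\sigma-1)b\in h+\FF_p$, and taking
traces would give $0=1$.

Write $w=EG$ with $G\in A'$. Then $\bar G=t^N$, so $G$ has at most $qN$
geometric zeros on the generic fiber of $B'$. Thus $\nu\le l+1+qN$ in
Fact~\ref{smooth}, which proves the first assertion. If $\bar c_1$ defines $M$,
its jump is $l+qN$. Then the normalization of $B'$ in $\Frac(B')(w^{1/p})$ is a
power series ring that lifts the integers of $M$. Since $\sigma w=\xi^pw$, the
rule $w^{1/p}\mapsto\xi w^{1/p}$ extends $\sigma$ to an automorphism of order
$pq$. Its $q$-th power reduces to $y\mapsto y+1$, so its reduction generates
$\Gal(M|K_{k'})$.
\end{proof}

\partt{C}{Finishing the proof of Key Lemma~\ref{key}}

It remains to choose $h$ and $f$, which is a problem in characteristic $p$.

\begin{lemma}\label{variation}
Let $h\in J$ with $\Tr h=1$. Let $x\in L_{k'}$ satisfy $v_L(x)\ge-q_0(m+N)$ and
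$(\sigma-1)x\in J$. Then
\[
\Theta\big(h+(\sigma-1)x\big)-\Theta(h)-\Theta\big((\sigma-1)x\big)+x
\in t^{-N}k'[[t]].
\]
\end{lemma}

\begin{proof}
Take a second set of indeterminates $D_i=\sigma^iD$. Call a form of degree $p$
over $\FF_p$ in two such sets \textsf{mixed} if each of its monomials involves
both sets. No mixed monomial is fixed by $\tau$. So an invariant mixed form is
a trace of a mixed form, both for $\tau$ and for $\sigma$. In particular
\[
\Nm(H+D)-\Nm H-\Nm D=\tr V
\]
with $V$ mixed. Put
\[
U=\bar\Phi(H+D)-\bar\Phi(H)-\bar\Phi(D)-S\Big(\sum_{i=0}^{p-1}i\,\tau^iV\Big).
\]
For every $g\in L_{k'}$ one has $y_0\tr g=\tr(y_0g)-\sum i\,\tau^ig$. So the
element in the statement is
\[
\Tr\Big(y_0V\big(h,(\sigma-1)x\big)\Big)+\Big(U\big(h,(\sigma-1)x\big)+x\Big).
\]
The argument of the trace has valuation at least $-l-qN-pd_0\ge-qN-d$. By
\eqref{trace}, the first summand lies in $t^{-N}k'[[t]]$.

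For the second, note that $(\tau-1)\sum i\,\tau^i=-\tr$ in characteristic $p$.
So by \eqref{cocycle}, $(\sigma-1)U$ is the mixed part of
$-\Tr(H+D)^{p-1}(H+D)$. Substitute $D=(\sigma-1)X$, with new indeterminates
$X_i=\sigma^iX$. Then $\Tr D=0$, and it follows that
\[
U\big(H,(\sigma-1)X\big)+\Tr(H)^{p-1}X
\]
is a $\sigma$-invariant mixed form in $H$ and $X$. It is therefore $\Tr$ of a
mixed form. By \eqref{diff}, a mixed monomial evaluated at $(h,x)$ has
valuation at least
\[
-q_0N-d_0-(p-1)q_0(m+N)\ge-qN-d .
\]
We conclude by \eqref{trace} again.
\end{proof}

By \eqref{diff} and \eqref{trace}, $\Tr(J\cap L)=t^sk[[t]]$ with
$s=\lfloor((p-1)(m+1)-N)/p\rfloor$. As $N\ge(p-1)m$, we have $s\le0$. So there
is $b\in J\cap L$ with $\Tr b=1$.

Extend $\sigma$ to the cyclic extension defined by $\wp(y)=a$. Then
$\sigma y=y+b_1$, with $b_1\in L$ and $\Tr b_1\in\FF_p^\times$. Multiplying $a$
and $f_0$ by an element of $\FF_p^\times$, we may assume $\Tr b_1=1$. Then
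$b_1-b\in(\sigma-1)L$, and \eqref{theta} gives
\begin{equation}\label{compare}
a\equiv\Theta(b)+f\pmod{\wp(L)}\qquad\text{for some } f\in K .
\end{equation}
Make $\mu=\|f\|$ minimal modulo $\wp(K)$. We claim that $\mu\le m+N$. Suppose
not.

\underline{Case 1}: $p\nmid\mu$. Then $f$ has geometric jump greater than
$l+qN$ over $L$. But $a+f_0$, $f_0$ and, by Lemma~\ref{family}, $\Theta(b)$ all
have geometric jump at most $l+qN$. This contradicts \eqref{compare}.

\underline{Case 2}: $p\mid\mu$. Then the leading coefficient of $f$ is not in
$k^p$, and this remains true when $f$ is expanded in $z$. By \eqref{theta},
$v_L(\Theta(b))\ge-qN-pd_0-l>-q(m+N+1)$, and $a$ satisfies the last bound as
well. So $f+\Theta(b)-a$ has the same leading term as $f$, and it cannot lie in
$\wp(L)$. This proves the claim.

To absorb $f$ we use the elements introduced by \textsc{Sen} \cite{Sen}. For
$N<j\le m+N$ put
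\[
x_j=\Big(\prod_{i=0}^{q_0-1}\sigma^iz\Big)^{-j},\qquad
\Delta_j=x_j^p-\Theta\big((\sigma-1)x_j\big).
\]
Since $\sigma x_j/x_j=(\tau z/z)^{-j}$, we have
$v_L((\sigma-1)x_j)\ge l-q_0j\ge-q_0N-d_0$. So Lemma~\ref{variation} applies to
every $k'$-multiple of $x_j$. By \eqref{theta}, $\Delta_j$ lies in $K$, and
$v_L(\Theta((\sigma-1)x_j))\ge(p-1)l-qj>v_L(x_j^p)$. Hence
$v_K(\Delta_j)=-j$. For $c\in k'$ and any $h\in J$ of trace $1$,
Lemma~\ref{variation} reads
\[
\Theta\big(h+(\sigma-1)cx_j\big)\equiv\Theta(h)+\wp(cx_j)-c^p\Delta_j
\pmod{t^{-N}k'[[t]]}.
\]
The $\Delta_j$ form a $k$-basis of $t^{-m-N}k[[t]]/t^{-N}k[[t]]$, and
$k\subset k'^{\,p}$. So there are $c_j\in k'$ with
$f\equiv-\sum c_j^p\Delta_j$. Put $h=b+(\sigma-1)\sum c_jx_j$. Applying the
last formula once for each $j$, and using \eqref{compare}, we get
\[
a+f_0\in\Theta(h)+t^{-N}k'[[t]]+\wp(L_{k'}).
\]
Lemma~\ref{family} now completes the proof of Key Lemma~\ref{key}. \qed

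\section{Proof of Theorems \ref{tower} and \ref{absolute}}

\partt{A}{Prescribed quotients}

Let $R\subset R'$ be as in Theorem~\ref{tower}, 1). The $p$-th powers in
$R'/\lambda$ form a subring that contains the images of $W(k)$ and $\varpi$,
hence the image of $R=W(k)[\varpi]$. So an element of $\mm$ is
$a^p+\lambda e$, with $a\in\mm'$ and $e\in R'$. Now $k'$ is perfect, and
$\lambda$ is a unit times $(\zeta_{p^2}-1)^p$. Hence
$\lambda e\equiv a_1^p$ modulo $\lambda\mm'$ for some $a_1\in\mm'$. Also
$a^p+a_1^p\equiv(a+a_1)^p$ modulo $\lambda\mm'$. Thus \eqref{F} holds. By
Fact~\ref{asw}, Key Lemma~\ref{key} applies with $f_0=0$. This proves 1).

Above a branch point of degree prime to $p$ there is one of degree prime to $p$
over $R'$, and it is a branch point of every prolongation. So 1) can be
iterated. The chain of rings $R[\varpi^{1/p^i}]$ gives 2). The chain
$W(k)[\zeta_{p^{n+i}}]$ gives 3), because $\xi^p-1\equiv(\xi-1)^p$ modulo $p$.
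This proves Theorem~\ref{tower}. \qed

\partt{B}{Descent from $k$ to $k^p$}

\begin{lemma}\label{descent}
Let $k$ be any field of characteristic $p$. Let $M=k\lps x$ be totally ramified
and cyclic of degree $pq$ over $K\supset k$, where $q=p^n$ and $n\ge1$. Let
$L$ be the subextension of degree $q$, and let $m$ and $m+N$ be the last upper
jumps of $L|K$ and $M|K$. Take $t=N_{M|K}(x)$ as uniformizer of $K$, and put
$K_0=k^p\lps t$.
\begin{itemize}
\item[1)] There is a totally ramified cyclic extension $L_0|K_0$ with
$L=(L_0)_k$.
\item[2)] $M|L$ is given by $\wp(y)=a+f_0$, where $a\in L_0$ defines a cyclic
extension of $K_0$ of degree $pq$, $\|a\|\le m+N$, and $f_0\in t^{-N}k[[t]]$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\mu=m+N$. Let $(f_i)$ be any reduced vector for $M|K$, with solution
$(y_i)$. For a derivation $\delta$ of $M$ set
\[
\omega(\delta)=\sum_{i=1}^{n+1}f_i^{p^{n+1-i}-1}\delta f_i
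=-\sum_{i=1}^{n+1}y_i^{p^{n+1-i}-1}\delta y_i ,
\]
where the equality follows from Fact~\ref{serre}. We have
$p^{n+1-i}\|f_i\|\le\mu$. Since $(y_i^p)=(y_i)+(f_i)$ and Witt addition is
isobaric, it follows that $p^{n+1-i}\|y_i\|\le\mu/p$.

Put $z=N_{M|L}(x)$, and let $\partial$ be a derivation of $k$. For
$s\in\{t,z,x\}$ let $\partial_s$ act on the coefficients of series in
$k\lps s$, and let $D_s=s\,d/ds$. Both extend uniquely to $M$. As $\partial_x$
does not lower valuations, $\|\omega(\partial_x)\|\le\mu/p$. We claim that
\begin{equation}\label{horizontal}
\|\omega(\partial_t)\|\le\mu/p,\qquad \|\omega(\partial_z)\|\le\mu/p .
\end{equation}
Let $s=t$ or $s=z$, and let $\Tr_s$ be the trace from $M$ to $k\lps s$. Write
$\partial_x=\partial_s+cD_s$ with $c\in M$, and put $\theta=D_sx/x$. Then
$c\theta=-\partial_sx/x$. Because $s$ is the norm of $x$, we have
$\Tr_s\theta=1$ and $\Tr_s(c\theta)=0$. Since $\omega(\partial_s)$ and
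$\omega(D_s)$ lie in $k\lps s$, we get
\[
\omega(\partial_s)=\Tr_s\big(\theta\,\omega(\partial_x)\big).
\]
The element $x\theta/s=dx/ds$ generates the inverse different. So
$\Tr_s(\theta s^jxk[[x]])\subset s^{j+1}k[[s]]$ for all $j$, which means that
$g\mapsto\Tr_s(\theta g)$ does not lower valuations. This proves
\eqref{horizontal}.

To 1): We have $\|\omega(D_t)\|=\mu$. Indeed, the last index $i$ with
$m_i>pm_{i-1}$ gives a term of pole order $\mu$, and all other terms have
smaller pole order. From $\partial_z=\partial_t+(\partial_zt/t)D_t$ and
\eqref{horizontal} we get $v_K(\partial_zt/t)\ge\mu-\mu/p\ge m$. Moreover
$v_L(D_tz/z)=q-1-d=l-qm$. Hence
\[
v_L(\partial_tz/z)=v_L(\partial_zt/t)+v_L(D_tz/z)\ge l>0 .
\]
So every $\partial_t$ preserves $zk[[z]]$.

Since $K|K_0$ is purely inseparable, $L=L_0\otimes_{K_0}K$ for a cyclic
extension $L_0|K_0$, and every $\partial_t$ kills $L_0$. As $k_1\subset k$ runs
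over the finite extensions of $k^p$, the fields $L_0\otimes_{k^p}k_1$ have dense
union in $L$. So for some $k_1$, the $k_1$-vector space
$V=zk[[z]]\cap(L_0\otimes_{k^p}k_1)$ contains a uniformizer of $L$. All
derivations of $k_1|k^p$ extend to $k$, so they preserve $V$. Together with
$k_1$ they generate the ring ${\rm End}_{k^p}(k_1)$, by \textsc{Jacobson}
\cite{Ja}. Hence $V=(V\cap L_0)\otimes_{k^p}k_1$. So $L_0$ contains a
uniformizer of $L$, and 1) follows.

To 2): Choose a reduced vector for $L_0|K_0$, and extend it by Fact~\ref{asw}
to a reduced vector for $M|K$. For this vector
$\omega(\partial_t)=\partial_tf_{n+1}$. We have $\mu/p\le N$, and the common
kernel of the derivations of $k$ is $k^p$. So \eqref{horizontal} gives
$f_{n+1}=f+f_0$, with $f\in K_0$, $\|f\|\le\mu$ and $f_0\in t^{-N}k[[t]]$. Take
$a=f+c$, with $c\in L_0$ as in Fact~\ref{asw}. It defines the extension of
$K_0$ given by $(f_1,\dots,f_n,f)$.
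\end{proof}

\partt{C}{Concluding the proof of Theorem~\ref{absolute}}

To 1): The ring $R$ contains $\mathcal C[\zeta_{p^n}]$ for a Cohen ring
$\mathcal C$ of $k$. We first treat extensions of degree $p^n$ over this ring,
by induction on $n$ and for all fields at once.

Let $n=1$. The extension is given by $\wp(y)=f$, with $f\in k[t^{-1}]$ of
degree $m$ prime to $p$. Lift $f$ to $\tilde f\in\mathcal C[T^{-1}]$ of the
same degree. By Fact~\ref{smooth}, $w=1+\lambda^p\tilde f$ defines a smooth
lifting. The point $T=0$ is totally ramified, so the point above it is rational
and fixed. We move it to $Z=0$.

For the step from $q=p^n$ to $pq$, apply Lemma~\ref{descent}. Let $\varphi$ be
an endomorphism of $\mathcal C$ lifting the Frobenius of $k$. Put
$\xi=\zeta_{pq}$ and
\[
R=\varphi(\mathcal C)[\xi^p]\subset R'=\mathcal C[\xi].
\]
The residue fields are $k^p\subset k$. Every element of $R$ is a $p$-th power
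in $R'/p$, and $\xi^p-1\equiv(\xi-1)^p$ modulo $p\mm'$. So \eqref{F} holds. By
induction, $L_0|K_0$ has a smooth lifting over $R$ with a rational, totally
ramified branch point. Key Lemma~\ref{key} prolongs it over $R'$. The branch
point stays totally ramified, since no proper subgroup of $\ZZ/pq$ maps onto
$\ZZ/q$. This completes the induction.

Now let the degree be $p^je$, with $j\le n$ and $p\nmid e$. Then
$\zeta_e\in R$, and the subextension of degree $e$ is $K((ct)^{1/e})$ for some
$c\in k^\times$. Lift the subextension of degree $p^j$ as above, with the fixed
point $Z=0$ lying over $T=0$. Adjoin $(\tilde cT)^{1/e}$, where $\tilde c$
lifts $c$. Since $T$ is a unit times $Z^{p^j}$, this amounts to adjoining an
$e$-th root of a unit times $Z$. The normalization is the required lifting.

To 2): Lift $X$ to a smooth projective $R$-curve. By formal patching
\cite[Propositions 1.2.2 and 1.2.4]{Sa}, a $G$-cover lifts over this curve as
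soon as its completions at the branch points do. At a branch point $x$ the
completed local ring of the lifted curve is $R_x[[T]]$, with $R_x$ the
unramified extension of $R$ with residue field $k(x)$.

Put $K=k(x)\lps t$. The local cover is induced from a homomorphism $\rho$ of
$\Gal_K$ onto a decomposition group $D$, with inertia group $I$. The projection
$\Gal_K\to\Gal_{k(x)}$ has a section. Indeed, compatible roots of $t$ split the
tame quotient, and this splitting lifts because $\Gal_{k(x)}$ has
$p$-cohomological dimension at most one. Let $\rho_0$ be the composite of the
projection, the section and $\rho$. As $I$ is central, $\chi=\rho\rho_0^{-1}$
is a homomorphism to $I$. It agrees with $\rho$ on inertia, so it defines a
totally ramified extension with group $I$.

Lift $\chi$ over $R_x$ by 1), and lift the unramified $\rho_0$ to an \'etale
$D$-torsor over $R_x$. Their product under $I\times D\to D$ is a $D$-cover.
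After an unramified extension of $R_x$ it is induced from the lifting of
$\chi$. Hence it is smooth and lifts the given local cover. \qed

\section{Proof of Theorem \ref{sharp}}

In this section $k$ is perfect. Consider a smooth lifting of degree $p^{r+1}$
over $R'$, with subextensions $B_j$ of degree $p^j$ and generator $\sigma$.
Suppose that $T=x_0$ is a rational branch point of $B_1$. It is totally
ramified. Choose a parameter $Z_{r+1}$ of $B_{r+1}$ vanishing above it, and let
$Z_j$ be its norm to $B_j$. Then $B_j=R'[[Z_j]]$, and up to units
$Z_j=Z_{j+1}^p$ and $T-x_0=Z_1^p$.

For rational $s>0$, the Gauss valuations
\[
w\Big(\sum c_iZ_j^i\Big)=\min_i\big(v(c_i)+is/p^j\big)
\]
are therefore compatible with each other and $\sigma$-invariant. If
$g\in B_j$ has nonzero reduction, then $w(g)$ is the sum of
$\min(s/p^j,v(Z_j))$ over its zeros. Put $I_j=\sigma Z_j/Z_j-1$. If $m$ is the
first jump, $I_j$ has $m$ zeros, one above each of the other branch points $x$
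of $B_1$. Hence
\begin{equation}\label{Ij}
w(I_j)=ms/p^j\qquad\text{if $v(x-x_0)\ge s$ for all these $x$.}
\end{equation}

\partt{A}{Roots of the uniformizer are needed}

\begin{proposition}\label{roots}
Let $r\ge1$ and $\zeta_p\in R$. Let $\mu\in\mm$ satisfy $v(\mu)\le v(\lambda)$
and $v(\mu)<1-1/p$. For all large $m$ prime to $p$, the equation
\[
E^p=H^p+\lambda^pT^{-m},\qquad H=1+\varpi T^{-p^r},
\]
defines a smooth lifting of degree $p$, branched at $T=0$, with the following
property. If over some $R'$ it is contained in a smooth lifting of a cyclic
extension of degree $p^{r+1}$, then $\varpi$ is a $p^r$-th power in $R'/\mu$.
\end{proposition}

\begin{proof}
For $m>p^{r+1}$ the right side has $m$ zeros and one pole, so the lifting is
smooth by Fact~\ref{smooth}. Take $x_0=0$ and $s=pv(\lambda)/m$, with $m$ so
large that $p^rs<v(\varpi)$. Then $w(H-1)>0$, and all nonzero branch points
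have valuation $s$. By \eqref{Ij}, $w(I_{j+1})=v(\lambda)/p^j$.

\underline{Step 1}: \textit{The trace from $B_{j+1}$ to $B_j$ raises $w$ by at
least $1$.} To check this we may enlarge $R'$. Then $\Frac B_{j+1}$ has a
Kummer generator $W$ with $w(W)=0$ and
$W^{p^{j+1}}=(H^p+\lambda^pT^{-m})G^p$, for some $G\in\Frac R'[[T]]$. The
residue field of $w$ on $\Frac R'[[T]]$ is a rational function field $k'(U)$.
The first factor reduces to $1+cU^{-m}$ with $c\ne0$, which is not a $p$-th
power. So the residue of $W$ has degree $p^{j+1}$ over $k'(U)$, and the $W^i$
with $0\le i<p^{j+1}$ form a $w$-orthogonal basis over $\Frac R'[[T]]$. The
trace multiplies each of them by $0$ or $p$.

\underline{Step 2}: \textit{Approximating $I_1$.} For
$g=\sum c_iZ_{j+1}^i$ put $\phi(g)=\sum c_i^pZ_j^i$. The element $1+I_j$ is the
norm of $1+I_{j+1}$. Expand it as the sum of the norms of the terms, plus a
trace of mixed products. Each mixed product contains a conjugate of a term of
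$I_{j+1}$. So Step 1 gives
\[
w\big(I_j-\phi(I_{j+1})\big)\ge1+v(\lambda)/p^j .
\]
If $w(f),w(g)\ge0$ and $w(f-g)\ge1$, then $w(\phi f-\phi g)\ge2$. Hence
$w(I_1-\phi^rI_{r+1})\ge1+v(\lambda)/p$. Write $Z=Z_1$, so that
$w(Z)=v(\lambda)/m$. The coefficient of $Z^i$ in $I_1$ thus differs from a
$p^r$-th power by an element of valuation at least
\begin{equation}\label{precision}
1-\frac1p-\frac{i-m}{m}\,v(\lambda).
\end{equation}

\underline{Step 3}: \textit{Recovering $\varpi$.} Let $\Omega=R'/\mu$, and let
$\Omega_0$ be its subring of $p^r$-th powers. Fix $\nu$ with
$\varpi^\nu\in\mu R$, and put $e=p^{r+1}$. We take $m$ so large that
\eqref{precision} is at least $v(\mu)$ for $i\le m+e\nu$. This choice does not
depend on $R'$.

The elements $I_1$ and $Z^mE$ have the same divisor, and $Z^mE\equiv Z^mH$
modulo $\lambda B_1$. So in $\Omega[[Z]]$ we have $I_1=Z^{m-e}I$, where $I$ is
a unit times $T^{p^r}+\varpi$. The ideal $(I)$ contains $T^{p^r\nu}$, hence
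$Z^{e\nu}$. It is therefore generated by the truncation of $I$ in degrees at
most $e\nu$, which has coefficients in $\Omega_0$. By Weierstrass preparation
over $\Omega_0$, we get $(I)=(Q)$ for a distinguished polynomial
$Q\in\Omega_0[Z]$ of degree $e$. Now $T^{p^r}$ lies in $\Omega_0[[Z]]$, so its
remainder on division by $Q$ has coefficients in $\Omega_0$. This remainder is
$-\varpi$.
\end{proof}

\textit{Proof of assertion} 2). Choose $R_1\ni\zeta_{p^{n+r}}$ with a
uniformizer $\varpi_1$ such that $\mu=\varpi_1^2$ is allowed in
Proposition~\ref{roots}. Apply the proposition over $R_1$, with $n+r-1$ in
place of $r$, and embed the special fiber in a cyclic extension of degree
$p^{n+r}$. By Theorem~\ref{tower}, the lifting prolongs to degree $p^n$ over
$R=R_1[\varpi_1^{1/p^{n-1}}]$. Suppose that the result prolongs to degree
$p^{n+r}$ over $R'$. Then $\varpi_1$ is a $p^{n+r-1}$-th power modulo
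$\varpi_1^2$. So $p^{n+r-1}$ divides $e(R'/R_1)$, and $p^r$ divides $e(R'/R)$.
\qed

\medskip
\textit{Proof of assertion} 1). Sufficiency is Theorem~\ref{tower}. For odd
$p$, necessity is Proposition~\ref{roots} with $r=1$ and $\mu=\lambda$.

Let $p=2$ and $i=\zeta_4$. Choose a large odd $h$ such that $m=2h-1$ is prime
to the absolute ramification index of $R'$. Put $H=T^h+\varpi T^{h-1}$, and
consider the smooth lifting
\[
y^2+Hy=T,\qquad E=H+2y,\qquad E^2=H^2+4T=T\,Q(T).
\]
By its Newton polygon, $Q$ is irreducible over $\Frac R'$. Suppose that this
lifting prolongs over $R'$ to one with upper jumps $(m,2m)$. Put $A'=R'[[T]]$.

Take a Kummer generator $W$ of the prolongation. Then $W^2=EG$ with
$G\in\Frac A'$. We may multiply $W$ by $E$ and by elements of $\Frac A'$, and
the uniformizer of $R'$ is unramified. So we may assume that $G\in A'$ is
squarefree, prime to $Q$, and has nonzero reduction. Its zeros other than $T=0$
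are the $m$ new branch points. Thus $\ord\bar G$ is $m$ or $m+1$.

Write $W=\gamma+\gamma_1Z_2$ with $\gamma,\gamma_1\in B_1$. From
$2W=\gamma_1(Z_2-\sigma^2Z_2)$ we get $\gamma_1\in2B_1$. Hence
$\sigma\gamma\equiv i\gamma$ modulo $2$, and $\gamma^2\equiv EG$ modulo $4$.
Since $\sigma y=-H-y$, the first congruence says that
\[
\gamma=bH+(1+i)a+(1+i)by\qquad\text{with } a,b\in A' .
\]
Comparing the coefficients of $1$ in the basis $1,y$, the second gives
\[
HG\equiv b^2H^2+2(1+i)abH+2i(a^2+b^2T)\pmod 4 .
\]
So $a^2+b^2T\equiv Hu$ modulo $2$ for some $u\in A'$. Also
$2\ord\bar b=\ord\bar G-h$, which equals $h-1$ by parity. Hence
$\bar a^2+\bar b^2t$ has order at most $h$, and $u$ is a unit. Thus $H$ is,
modulo $2$, the Weierstrass polynomial of a series whose coefficients lie in
the subring of squares of $R'/2$. Its coefficient $\varpi$ then lies in that
subring as well. \qed

\partt{B}{The branch point is needed}

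We prove assertion 3). Put $h=p^a$ and $m=ph-1$. By Fact~\ref{smooth},
\[
E^p=(T^h+\varpi)^p+\lambda^pT
\]
defines a smooth lifting of $\wp(y)=t^{-m}$. Each branch point $x$ satisfies
$x^h\equiv-\varpi$ modulo $\lambda$. So $v(x)=v(\varpi)/h$, and any two branch
points satisfy $v(x-x_0)\ge v(\lambda)/h$.

Suppose that the lifting prolongs over $R'$ to one with upper jumps $(m,pm)$.
Fix a branch point $x_0$ of the given lifting, and put $s=2v(\varpi)/h$. We
claim that all $pm+1$ geometric branch points $x$ of the prolongation satisfy
$v(x-x_0)\ge s$. Granting this, they all have valuation $v(\varpi)/h$, and
their product lies in $R'$. So $h$ divides $(pm+1)\,e(R'/R)$, hence $e(R'/R)$,
as asserted.

To prove the claim we may enlarge $R'$ and use the valuation $w$ attached to
$x_0$ and $s$. Put $\tau=\sigma^p$ and
\[
\alpha=ms/p^2,\qquad \beta=w(\tau Z_2/Z_2-1)>0 .
\]
The hypothesis on $\varpi$ gives $p^2\alpha<v(\lambda)/2$. By \eqref{Ij},
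$\sigma-1$ raises $w$ by at least $\alpha$ on $\Frac B_2$, and by at least
$p\alpha$ on $\Frac B_1$. The series $\tau Z_2/Z_2-1$ has $(p^2-p+1)m$ zeros,
namely the ramification points other than $Z_2=0$. So
$\beta\le(p^2-p+1)\alpha$, and the claim says that equality holds. The reverse
inequality is a form of an inequality of \textsc{Hyodo} \cite{Hy}. Here is a
direct proof.

Let $\xi=\zeta_{p^2}$, and choose $W$ with $\sigma W=\xi W$ and $w(W)=0$. The
basis $1,Z_2,\dots,Z_2^{p-1}$ over $\Frac B_1$ is $w$-orthogonal. Let
$\gamma\in\Frac B_1$ be the coefficient of $1$ in $W$. Then
\[
v(\lambda)=w\big((\tau-1)W\big)=w(W-\gamma)+\beta .
\]
In particular $w(\gamma)=0$. We have
$(\sigma-\xi)\gamma=-(\sigma-\xi)(W-\gamma)$ and $v(\xi-1)>\alpha$. So
$c=\sigma\gamma/(\xi\gamma)-1$ satisfies
\[
w(c)\ge v(\lambda)-\beta+\alpha>v(\lambda)/2 .
\]
The norm of $1+c$ from $\Frac B_1$ to $\Frac R'[[T]]$ is $\xi^{-p}$. Hence the
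trace of $c$ has valuation exactly $v(\lambda)$. This trace operator is
$(\sigma-1)^{p-1}$ modulo $p$, and $(p-1)p\alpha<1$. Therefore
\[
v(\lambda)\ge w(c)+(p-1)p\alpha\ge v(\lambda)-\beta+(p^2-p+1)\alpha .
\]
This proves the claim, and with it Theorem~\ref{sharp}. \qed

\begin{remark}\label{globalex}
Each Kummer equation of degree $p$ chosen in this section defines a cover of
$\mathbb P^1_R$ with good reduction. Its special fiber is the curve
$\wp(y)=t^{-m}$, which is a quotient of the cyclic cover given by the Witt
vector $(t^{-m},0,\dots,0)$. A prolongation of the global lifting would give a
local one by completion at $t=0$. So these are also counterexamples to the last
clause of the Refined Oort Conjecture in its global form.
\end{remark}

\begin{thebibliography}{SOS}

\bibitem[Br]{Br} J.-L. Brylinski, \textit{Th\'eorie du corps de classes de Kato
et rev\^etements ab\'eliens de surfaces}, Ann. Inst. Fourier \textbf{33}
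(1983).

\bibitem[Da1]{Da1} H. Dang, \textit{Deforming cyclic covers in towers},
arXiv:2010.13614.

\bibitem[Da2]{Da2} H. Dang, \textit{The refined local lifting problem for
cyclic covers of order four}, arXiv:2107.01780.

\bibitem[GM]{GM} B. Green and M. Matignon, \textit{Liftings of Galois covers of
smooth curves}, Compositio Math. \textbf{113} (1998).

\bibitem[Ha]{Ha} T. Hayashi, \textit{The Strong Oort Conjecture in odd
characteristic}, arXiv:2612.26207.

\bibitem[Hy]{Hy} O. Hyodo, \textit{Wild ramification in the imperfect residue
field case}, Adv. Stud. Pure Math. \textbf{12} (1987).

\bibitem[Ja]{Ja} N. Jacobson, \textit{Galois theory of purely inseparable
fields of exponent one}, Amer. J. Math. \textbf{66} (1944).

\bibitem[KR]{KR} J. Kalita and A. Ray, \textit{The refined local lifting
conjecture for metacyclic groups}, arXiv:2611.29297 (the version with this
title).

\bibitem[Ka1]{Ka1} K. Kato, \textit{Vanishing cycles, ramification of
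valuations, and class field theory}, Duke Math. J. \textbf{55} (1987).

\bibitem[Ka2]{Ka2} K. Kato, \textit{Swan conductors for characters of degree
one in the imperfect residue field case}, Contemp. Math. \textbf{83} (1989).

\bibitem[Ob]{Ob} A. Obus, \textit{The (local) lifting problem for curves}, Adv.
Stud. Pure Math. \textbf{63} (2012); arXiv:1105.1530.

\bibitem[OW]{OW} A. Obus and S. Wewers, \textit{Cyclic extensions and the local
lifting problem}, Ann. of Math. \textbf{180} (2014).

\bibitem[Po]{Po} F. Pop, \textit{The Oort Conjecture on lifting covers of
curves}, Ann. of Math. \textbf{180} (2014), 285--322; preprint version
\textit{Lifting of curves}, arXiv:1203.1867.

\bibitem[Sa]{Sa} M. Sa\"\i di, \textit{Fake liftings of Galois covers between
smooth curves}, Adv. Stud. Pure Math. \textbf{63} (2012); arXiv:1010.1311.

\bibitem[SOS]{SOS} T. Sekiguchi, F. Oort and N. Suwa, \textit{On the
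deformation of Artin--Schreier to Kummer}, Ann. Sci. \'Ecole Norm. Sup.
\textbf{22} (1989).

\bibitem[SS]{SS} T. Sekiguchi and N. Suwa, \textit{On the unified
Kummer--Artin--Schreier--Witt theory}, preprint, Bordeaux, 1999.

\bibitem[Sen]{Sen} S. Sen, \textit{On automorphisms of local fields}, Ann. of
Math. \textbf{90} (1969).

\bibitem[Se1]{Se1} J.-P. Serre, \textit{Local Fields}, Springer, 1979.

\bibitem[Se2]{Se2} J.-P. Serre, \textit{Sur la topologie des vari\'et\'es
alg\'ebriques en caract\'eristique $p$}, Symposium internacional de
topolog\'\i a algebraica, Mexico, 1958.

\bibitem[Wi]{Wi} J.-P. Wintenberger, \textit{Le corps des normes de certaines
extensions infinies de corps locaux; applications}, Ann. Sci. \'Ecole Norm.
Sup. \textbf{16} (1983).

\end{thebibliography}

\end{document}
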